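\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,microtype,indentfirst}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\title{The Overfull Conjecture for Graphs without Small Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\emph{\textbf{Abstract}.}
The Overfull Conjecture predicts that a dense graph of maximum degree
$\Delta$ has an edge $\Delta$-coloring unless it has an overfull set.
Chen, Folz, and Shan recently proved it for graphs of large order $n$,
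and showed that its conclusion can fail once $\Delta$ falls below about
$n/4$. We show that, for nearly regular graphs, density can be replaced
by a condition on cuts that is best possible up to a polylogarithmic
factor. Call a cut essential if each side has at least $\Delta/2$
vertices. We prove that a nearly regular graph in which every essential
cut has at least $\Delta(\log n)^{O(1)}$ edges is of class~1 if and only
if it has no overfull set. No expansion is required, and $\Delta$ may be
polylogarithmic in $n$. In particular, every regular class~2 graph of
even order has an essential cut with at most $\Delta(\log n)^{O(1)}$
edges. This is a large-degree counterpart of the Jaeger--Swart
Conjecture on snarks. With no assumption on degrees or cuts, we prove
that every class~2 graph has a set $X$ of at least $\Delta/2$ vertices
that spans all but $\Delta(\log n)^{O(1)}$ of the $\Delta|X|/2$ edges
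permitted by the maximum degree.

\tableofcontents

\section{Introduction}\label{sec:intro}
Graphs are finite and simple and have at least one edge. Multigraphs may
have parallel edges but no loops, and $\mu(G)$ denotes the largest number
of edges joining two vertices. For $X\subseteq V(G)$, let $e_G(X)$ be the
number of edges inside $X$, and let $\partial_G X$ be the set of edges
with exactly one end in $X$. If $X$ is a nonempty proper subset, then
$\partial_GX$ is a \emph{cut} with \emph{sides} $X$ and $V(G)\setminus X$.
A \emph{$1$-factorization} partitions the edges into perfect matchings.

Let $G$ be a graph with $n$ vertices and maximum degree $\Delta$.
Vizing~\cite{Vizing} proved that its chromatic index is $\Delta$ or
$\Delta+1$, and $G$ is of \emph{class~1} or \emph{class~2} accordingly.
Deciding the class is NP-complete~\cite{Holyer}. A set $X$ of odd size is
\emph{overfull} if $e_G(X)>\Delta(|X|-1)/2$. The edges inside such a set
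cannot be covered by $\Delta$ matchings, so it forces class~2. The
Overfull Conjecture of Chetwynd and Hilton~\cite{CH} states that there is
no other obstruction when $\Delta>n/3$.

For large $n$, the regular case with $\Delta\ge n/2$ was settled by
Csaba, K\"uhn, Lo, Osthus, and Treglown~\cite{CKLOT}, and the range
$\Delta\ge(1+\eps)n/2$ by Chen, McDonald, and Shan~\cite{CMS}.
Chen, Folz, and Shan~\cite{CFS} then proved the conjecture for large $n$
in the sharp range $\Delta\ge2\lfloor(n-1)/8\rfloor$. Their
counterexamples below this range consist of pieces of about $\Delta$
vertices with few edges between them. This suggests that small cuts,
rather than low density, are responsible for the failure.

The corresponding question for cubic graphs is a conjecture of Jaeger and
Swart~\cite{JS}: every cyclically $7$-edge-connected cubic graph is of
class~1. It is open even if $7$ is replaced by a larger constant. For
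large degree, the general sufficient conditions in the literature assume
expansion. K\"uhn and Osthus~\cite{KO} treated regular robust expanders
of linear degree. Ferber and Jain~\cite{FJ} treated $\Delta$-regular
graphs of even order whose nontrivial eigenvalues have absolute value at
most $\Delta^{1-\eps}$, for $\Delta$ large in terms of $\eps$.

We prove that connectivity is enough. Set
\[
 \ell(n)=(\log n)^{10^4};
\]
we have not tried to optimize the exponent. A cut is \emph{essential} if
both sides have at least $\Delta/2$ vertices. Other cuts carry little
information, since in a $\Delta$-regular graph a set $X$ of fewer than
$\Delta/2$ vertices always has $\Delta|X|/2\le|\partial_GX|\le\Delta|X|$.

\begin{theorem}\label{thm:overfull}
There is an integer $n_0$ with the following property. Let $G$ be a graph
of order $n\ge n_0$, maximum degree $\Delta$, and minimum degree at least
$\Delta-\Delta/\ell(n)$. If every essential cut has at least
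$\Delta\ell(n)$ edges, then $G$ is of class~1 if and only if it has no
overfull set.
\end{theorem}

\begin{theorem}\label{thm:regular}
Let $G$ be a $\Delta$-regular graph of even order $n\ge n_0$. If every
essential cut has at least $\Delta\ell(n)$ edges, then $G$ has a
$1$-factorization.
\end{theorem}

The required size of a cut does not grow with the sizes of its sides.
Thus the theorems apply to graphs of polylogarithmic degree whose
diameter is $n/(\log n)^{O(1)}$, and they assume nothing about local
structure. By Proposition~\ref{prop:sharp}, the bound $\Delta\ell(n)$
cannot be lowered to $\Delta-1$.

Our third result concerns arbitrary graphs. It shows that the conclusion
of the Overfull Conjecture always holds approximately, with an error that
does not depend on the size of the set.

\begin{theorem}\label{thm:approx}
Every class~2 graph of order $n\ge n_0$ and maximum degree $\Delta$ has a
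set $X$ with $|X|\ge\Delta/2$ and
$e_G(X)>\Delta(|X|-\ell(n))/2$.
\end{theorem}

We give two consequences of Theorem~\ref{thm:regular}. For degrees above
a power of $\log n$, the first replaces the hypothesis of Ferber and Jain
by a one-sided spectral gap of polylogarithmic size.

\begin{corollary}
A $\Delta$-regular graph of even order $n\ge n_0$ whose second largest
adjacency eigenvalue is at most $\Delta-4\ell(n)$ has a $1$-factorization.
\end{corollary}
\begin{proof}
The standard eigenvalue bound gives
$|\partial_GX|\ge4\ell(n)|X|(n-|X|)/n$. This is at least $\Delta\ell(n)$
when $\Delta/2\le|X|\le n/2$.
\end{proof}

\begin{corollary}
A connected edge-transitive $\Delta$-regular graph of even order
$n\ge n_0$ with $\Delta\ge16\ell(n)$ has a $1$-factorization.
\end{corollary}
\begin{proof}
If the graph is not vertex-transitive, then it is bipartite and K\"onig's
Theorem applies. Otherwise we use the averaging argument of Coulhon and
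Saloff-Coste~\cite{CSC}. Let $\Delta/2\le|X|\le n/2$, and let $\rho$ be
the least radius for which the common size $b$ of the balls is at least
$2|X|$. For each ordered pair at distance at most $\rho$, spread one unit
of flow equally over its shortest paths. All edges receive the same load,
which is at most $2b\rho/\Delta$. At least $2|X|(b-|X|)\ge|X|b$ pairs are
separated by $X$, so $|\partial_GX|\ge\Delta|X|/(2\rho)$. A ball of radius
$\rho-1$ contains at least $(\rho-1)/3$ disjoint closed neighborhoods,
centered along a shortest path. Hence
$\rho\le1+6|X|/\Delta\le8|X|/\Delta$, and $|\partial_GX|\ge\Delta^2/16$.
\end{proof}

Our theorems do not contain the theorem of~\cite{CFS}, which permits
small cuts and vertices of low degree in the dense range. They also give
no information when $\Delta$ is smaller than $\ell(n)$, a range that is
covered by~\cite{FJ} for strong expanders. We do not know whether
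$\ell(n)$ can be replaced by a constant, or whether the minimum-degree
condition in Theorem~\ref{thm:overfull} is needed.

Section~\ref{sec:main} derives the three theorems from an extraction
theorem and an absorption theorem. Section~\ref{sec:prelim} collects the
tools. The extraction and absorption theorems are proved in
Sections~\ref{sec:extract} and~\ref{sec:absorb}, and
Section~\ref{sec:sharp} gives the sharpness construction.

\section{Proof of the main theorems}\label{sec:main}
We reserve a regular bipartite subgraph and then remove further regular
bipartite subgraphs until little of the graph remains. The remainder is
covered by perfect matchings completed inside the reserve, and K\"onig's
Theorem colors everything else. Random bipartitions were used in this way
by Perkovi\'c and Reed~\cite{PR} and by Ferber and Jain~\cite{FJ}.
Without expansion, an imbalance in one region may have to be corrected
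far away. We control this by R\"acke's hierarchical
decomposition~\cite{Racke}, which reduces the relevant cut conditions to
a linear number. As in~\cite{CFS}, the natural place to measure cuts is
the bipartite double cover.

Throughout, $n$ is sufficiently large, implicit constants are absolute,
and
\[
 \lambda=(\log n)^4,\qquad \eps=\lambda^{-5},\qquad
 L_1=\lambda^{20},\qquad \eta=\lambda^{-45}.
\]
For a function $f$ on vertices, we write $f(X)=\sum_{v\in X}f(v)$. We
write $G-B$ for the multigraph obtained by deleting the edges of $B$.

\subsection{Robust multigraphs}
A $d$-regular multigraph $G$ on a set $V$ of $n$ vertices, where
$1\le d\le n$, is \emph{$L$-robust} if $\mu(G)\le d/(8L)$ and every cut
with fewer than $dL$ edges has a side with fewer than $4L$ vertices. Each
vertex of such a side sends at least $d-4L\mu(G)\ge d/2$ edges across the
cut. Therefore
\begin{equation}\label{eq:robust}
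 |\partial_GX|\ge d\min\{|X|/2,\ |V\setminus X|/2,\ L\}
 \qquad(X\subseteq V).
\end{equation}
In particular, $G$ is $L'$-robust for every $L'\le L$. Also $d\ge8L$ and
$n>8L$.

\begin{theorem}\label{thm:robust}
Every $\eta^{-50}$-robust multigraph of sufficiently large even order $n$
has a $1$-factorization.
\end{theorem}

This follows from the next two theorems. In both, $G$ is an $L$-robust
$d$-regular multigraph of sufficiently large even order $n$.

\begin{theorem}\label{thm:extract}
Suppose that $L\ge\lambda^{30}$, and let $\mathcal E$ be a family of at
most $n^2$ subsets of $E(G)$. Then $G$ has a spanning bipartite
$\lceil3d/16\rceil$-regular subgraph $B$ such that $G-B$ is
$(L/10)$-robust and $|F\cap E(B)|\ge|F|/16-L_1d$ for every
$F\in\mathcal E$.
\end{theorem}

\begin{theorem}\label{thm:absorb}
Suppose that $L\ge\eta^{-50}$. There are a spanning
$\lceil3d/16\rceil$-regular subgraph $B$, with $G-B$ being
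$(L/10)$-robust, and a family $\mathcal E$ of at most $n^2$ subsets of
$E(G)$ with the following property. Let $R\subseteq G-B$ be a spanning
$k$-regular subgraph such that
\begin{enumerate}
\item $\eta^4d\le k\le\eta d$ and $R$ is $\eta^{-12}$-robust;
\item $|F\cap E(R)|\le\eta(|F|+8L_1d)$ for every $F\in\mathcal E$.
\end{enumerate}
Then $B\cup R$ has a $1$-factorization.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Take $B$ and $\mathcal E$ from Theorem~\ref{thm:absorb}, and set
$G_0=G-B$ and $J=\lceil16\log(1/\eta)\rceil$. For $0\le i<J$, apply
Theorem~\ref{thm:extract} to $G_i$ and the sets $F\cap E(G_i)$ with
$F\in\mathcal E$, and delete the resulting subgraph to obtain $G_{i+1}$.
This is possible because $10^{J+1}\le\eta^{-38}$, so that every $G_i$ is
$\eta^{-12}$-robust.

Each deletion multiplies the degree by a factor between $4/5$ and
$13/16$. Hence the degree $k$ of $R=G_J$ lies between $\eta^4d$ and
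$\eta d$. For $F\in\mathcal E$ we have
\[
 |F\cap E(G_{i+1})|\le\tfrac{15}{16}|F\cap E(G_i)|
   +(\tfrac{13}{16})^iL_1d .
\]
Summing a geometric series gives
$|F\cap E(R)|\le(15/16)^J(|F|+8L_1d)$, and $(15/16)^J\le\eta$. Thus
$B\cup R$ has a $1$-factorization. The other $J$ subgraphs are regular and
bipartite, so they have $1$-factorizations by K\"onig's Theorem.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:overfull} and~\ref{thm:regular}}
Write $\ell=\ell(n)$, $V=V(G)$, and $\beta(X)=\Delta|X|-2e_G(X)$. Thus
$\beta(\{v\})=\Delta$, and an odd set is overfull exactly when
$\beta(X)<\Delta$. The cut around any $\lceil\Delta/2\rceil$ vertices is
essential, so the cut condition implies $\Delta\ge\ell$.

Suppose that $G$ has no overfull set. If $n$ is odd, add an isolated
vertex. We add edges to obtain a $\Delta$-regular multigraph $G^*$. By
Hakimi's Theorem~\cite{Hakimi}, this is possible if the deficiencies
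$\Delta-d_G(v)$ have even sum and none exceeds the sum of the others. The
sum is even because the order is now even. If $n$ is odd, the second
condition says that $\beta(V)\ge\Delta$. If $n$ is even, it says that
$\beta(V\setminus\{v\})\ge\Delta$ for every $v$. So it holds in both
cases. In Theorem~\ref{thm:regular}, simply take $G^*=G$.

Every added edge has an end in $V$, whose deficiency is at most
$\Delta/\ell$. With $L=\ell/16$, this gives
$\mu(G^*)\le1+\Delta/\ell\le\Delta/(8L)$. Consider a cut of $G^*$ with
fewer than $\Delta L$ edges. One of its sides meets $V$ in a set $X$ with
$|X|<\Delta/2$. Each vertex of $X$ sends at least $\Delta/3$ edges of $G$
across the cut, so $|X|<3L$ and the side has fewer than $4L$ vertices.
Thus $G^*$ is $L$-robust. Since $\eta^{-50}=(\log n)^{9000}$,
Theorem~\ref{thm:robust} gives a $1$-factorization of $G^*$, and hence an
edge $\Delta$-coloring of $G$. The converse in
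Theorem~\ref{thm:overfull} is immediate.\qed

\subsection{Proof of Theorem~\ref{thm:approx}}
Keep the preceding notation, and suppose that $\beta(X)\ge\Delta\ell$
whenever $|X|\ge\Delta/2$. We show that $G$ is of class~1. As before,
$\Delta\ge\ell$. Since $G$ is simple,
\begin{equation}\label{eq:beta}
 \beta(X)\ge\Delta\min\{|X|/2,\ \ell\}\qquad(X\subseteq V).
\end{equation}
Adding an isolated vertex preserves~\eqref{eq:beta}, so assume that $|V|$
is even. The total deficiency $m=\beta(V)$ is then even and at least
$\Delta\ell$.

Set $h=\lfloor(\Delta-1)/2\rfloor$. On $\mathbb Z_m$, join vertices at
cyclic distance at most $h$, and also join antipodal vertices if $\Delta$
is even. This graph is $(\Delta-1)$-regular. Join each of its vertices to
one vertex of $V$ so that the resulting simple graph $G^*$ is
$\Delta$-regular. Its order $N$ is even and at most $2n^2$. Set
$L=(\log N)^{9000}$, so that $L\le\ell/1000$.

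Let $X\cup Z$ be a side of a cut of $G^*$ with fewer than $\Delta L$
edges, where $X\subseteq V$, $Z\subseteq\mathbb Z_m$, and $|Z|\le m/2$.
Every interval of $h+1$ elements of $\mathbb Z_m$ is a clique. No interval
contains between $h/4$ and $3h/4$ elements of $Z$, since
$h^2/16\ge\Delta L$. Sliding the interval and using $|Z|\le m/2$, we see
that every interval contains fewer than $h/4$ of them. Each vertex of $Z$
therefore has at least $3h/4$ neighbors in $\mathbb Z_m\setminus Z$, and
\[
 \Delta L>\beta(X)-|Z|+3h|Z|/4\ge\beta(X)+\Delta|Z|/3 .
\]
By~\eqref{eq:beta}, $|X|+|Z|<3L$. Hence $G^*$ is $L$-robust, and
Theorem~\ref{thm:robust} applies.\qed

\section{Preliminaries}\label{sec:prelim}
\subsection{Concentration and sampling}
We use two standard inequalities; see~\cite{JLR,McD}. If $Z$ is a sum of
independent variables with values in $[0,w]$, then Chernoff's inequality
gives
\[
 \mathbb P(|Z-\mathbb EZ|\ge a)\le
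 2\exp\bigl(-a^2/(2w(\mathbb EZ+a))\bigr).
\]
The same bound holds for a hypergeometric variable, with $w=1$. If $Z$ is
a function of independent variables and changing the $i$th one changes
$Z$ by at most $c_i$, then McDiarmid's inequality gives
$\mathbb P(|Z-\mathbb EZ|\ge a)\le2\exp(-2a^2/\sum c_i^2)$. Unless a
union bound is described explicitly, we apply these inequalities to
$O(n^2)$ events, each with failure probability at most $n^{-4}$.

\begin{lemma}[Karger and Stein~\cite{KS}; Karger~\cite{Karger}]
\label{lem:karger}
Let $H$ be a multigraph on at most $2n$ vertices in which every cut has at
least $c>0$ edges.
\begin{enumerate}
\item For each integer $j\ge1$, at most $(2n)^{2j}$ cuts have at most $jc$
edges.
\item Keep each edge independently with probability at least $p$, where
$pc\ge\lambda$. With probability at least $1-n^{-4}$, every cut keeps at
least a fraction $4p/5$ of its edges.
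\end{enumerate}
\end{lemma}
Part~(2) follows from part~(1) and Chernoff's inequality. For a
disconnected multigraph, we apply the lemma to each component.

\subsection{A laminar family of cuts}
A \emph{demand graph} for $H$ is a graph $D$ on $V(H)$ with nonnegative
edge weights, each edge joining two vertices in one component of $H$. Let
$D(\partial X)$ be the total weight of its edges leaving $X$.

\begin{theorem}[R\"acke~\cite{Racke}]\label{thm:racke}
Every multigraph $H$ on at most $2n$ vertices has a laminar family
$\mathcal F(H)$ of nonempty proper subsets of its components with the
following property. If a demand graph satisfies
$D(\partial Y)\le a|\partial_HY|$ for all $Y\in\mathcal F(H)$, then
$D(\partial X)\le\lambda a|\partial_HX|$ for all $X\subseteq V(H)$.
\end{theorem}
Indeed, $\mathcal F(H)$ consists of the clusters of R\"acke's
decomposition trees. Such demands can be routed in the trees with
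congestion $a$, and hence in $H$ with congestion $O(a\log^3n)$. Being
laminar, $\mathcal F(H)$ has at most $2|V(H)|$ members.

\begin{corollary}\label{cor:signed}
Let $b:V(H)\to\mathbb R$ have sum zero on each component, and suppose that
$|b(Y)|\le a|\partial_HY|$ for all $Y\in\mathcal F(H)$. There is a demand
graph $D$ joining positive vertices to negative vertices, with weighted
degree $|b(v)|$ at each $v$, such that
$|b(X)|\le D(\partial X)\le\lambda a|\partial_HX|$ for all $X$. If $b$ is
integral, then so is $D$.
\end{corollary}
\begin{proof}
Process the members of $\mathcal F(H)$ from smaller to larger, and then
the components. In each set, match as much of the remaining positive mass
as possible with remaining negative mass. Then $D(\partial Y)=|b(Y)|$ for
every $Y\in\mathcal F(H)$, and Theorem~\ref{thm:racke} applies.
\end{proof}

\subsection{The double cover}
For the rest of this section and in Sections~\ref{sec:extract}
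and~\ref{sec:absorb}, let $G$ be an $L$-robust $d$-regular multigraph on
$V$, with $n=|V|$ even and $L\ge\lambda^{30}$, and set $\mu=\mu(G)$. The
\emph{double cover} of a multigraph has two \emph{copies} $v^+,v^-$ of
each vertex $v$, and two \emph{lifts} $u^+v^-,u^-v^+$ of each edge $uv$.
Set $s(v^\pm)=\pm1$. The next lemma shows that a small cut in the double
cover of $G$, with two large sides, arises only when $G$ is nearly
bipartite.

\begin{lemma}\label{lem:host}
There are a set $Q\subseteq E(G)$ and a number $T$ such that the double
cover $\Gamma$ of $G-Q$ has minimum degree at least $d/2$,
\begin{equation}\label{eq:host}
 |\partial_\Gamma Y|\ge d\min\{|Y|/4,\ |C\setminus Y|/4,\ T\}
\end{equation}
for every subset $Y$ of a component $C$ of $\Gamma$, and one of the
following holds.
\begin{enumerate}
\item \emph{Ordinary case:} $Q=\emptyset$, $T=L_1$, and $\Gamma$ is
connected.
\item \emph{Bipartite case:} $Q$ is the set of edges inside the parts of a
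partition $V=A_1\cup A_2$, $|Q|\le3dL_1$, $T=L/8$, and $G-Q$ is connected.
\end{enumerate}
\end{lemma}
\begin{proof}
In the double cover of $G$, a set $S$ with $|S|<4L_1$ has at least
$d|S|/2$ leaving edges. So the ordinary case holds unless some cut with
side $S$ has fewer than $dL_1$ edges and both sides of size at least
$4L_1$. Let $S^\pm=\{v:v^\pm\in S\}$. Submodularity, applied to $S$ and
its image under the interchange of copies, gives
\[
 |\partial_G(S^+\cap S^-)|+|\partial_G(S^+\cup S^-)|<dL_1 .
\]
By~\eqref{eq:robust}, each of these two sets has fewer than $2L_1$
vertices or misses fewer than $2L_1$ vertices. The sizes of $S$ and its
complement force the intersection to be small and the union to be large.
Thus $S$ differs in fewer than $4L_1$ vertices from
$\{v^+:v\in S^+\}\cup\{v^-:v\notin S^+\}$. The latter set has fewer than
$5dL_1$ leaving edges, and these are the lifts of the edges inside $S^+$
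or inside $V\setminus S^+$.

Let $(A_1,A_2)$ be a maximum cut of $G$, and define $Q$ and $T$ as in~(2).
Then $|Q|\le3dL_1$, and $G-Q$ has minimum degree at least $d/2$. If a cut
of $G-Q$ has fewer than $dT$ edges, then the corresponding cut of $G$ has
fewer than $2dT$ edges. By~\eqref{eq:robust}, one side has fewer than
$4T$ vertices. Each of them sends at least $d/2-4T\mu\ge d/4$ edges of
$G-Q$ across the cut. Hence $G-Q$ is connected and satisfies the bound
in~\eqref{eq:host}. Finally, $\Gamma$ consists of two copies of $G-Q$.
\end{proof}

Fix $Q$, $T$, and $\Gamma$. We call the edges of $Q$ \emph{special}, and
write $\partial$ for $\partial_\Gamma$. In both cases,
\begin{equation}\label{eq:basic}
 T\ge\lambda^{20},\qquad |Q|\le\eps dT,\qquad \mu\le d/(8T).
\end{equation}
A member $Y$ of $\mathcal F(\Gamma)$ is \emph{large} if
$|\partial Y|\ge dT$. Every other member, lying in a component $C$,
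satisfies
\begin{equation}\label{eq:small}
 |\partial Y|\ge\tfrac d4\min\{|Y|,|C\setminus Y|\}.
\end{equation}
For a subgraph $P$ of $\Gamma$, possibly weighted, set
$\langle P,Y\rangle=\sum_{v\in Y}s(v)d_P(v)$. The ends of an edge have
opposite signs, so only edges of $\partial Y$ contribute to this sum.

In the bipartite case, assume $|A_1|\ge|A_2|$. Let $\tau$ equal $1$ on
$A_1$ and $-1$ on $A_2$, and set $\iota=\tau(V)/2$, an integer. For an
edge set $F$, let $\omega(F)$ be its number of edges inside $A_1$ minus
its number inside $A_2$. Counting degrees shows that
\begin{equation}\label{eq:omega}
 \omega(F)=k\iota\quad\text{for every spanning $k$-regular subgraph $F$
 of $G$}.
\end{equation}
In particular, $0\le\iota\le3L_1$.

\subsection{Deleting vertices and finding factors}
For $X\subseteq W\subseteq V(\Gamma)$, an \emph{extension} of $X$ from $W$
is a set $X^*\subseteq V(\Gamma)$ with $X^*\cap W=X$. It is \emph{minimum}
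if $|\partial X^*|$ is as small as possible. A subgraph $P$ of $\Gamma$
with vertex set $W$ is \emph{$\gamma$-full} if every $X\subseteq W$ has an
extension with $|\partial_PX|\ge\gamma|\partial X^*|$. In that case the
components of $P$ are the nonempty intersections of $W$ with the
components of $\Gamma$, and every cut of such a component has at least
$\gamma d/4$ edges, by~\eqref{eq:host}.

A set $Z\subseteq V(\Gamma)$ is \emph{$a$-thin} if every vertex of
$\Gamma$ has at most $ad$ edges to $Z$ and, for every large $Y$, at most
$a|\partial Y|$ edges of $\partial Y$ meet $Z$.

\begin{lemma}\label{lem:delete}
Let $P$ be a $\gamma$-full subgraph on $W$, and let $Z\subseteq W$ be
$a$-thin. Then $P-Z$ is $(\gamma-8\lambda a)$-full.
\end{lemma}
\begin{proof}
For each $z\in Z$ and each two edges at $z$, place a demand of weight
$1/d_\Gamma(z)$ between their other ends. Let $D$ be the total demand. For
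a set $Y$, let $g_z(Y)$ be the smaller of the numbers of edges from $z$ to
$Y$ and to its complement. The contribution of $z$ to $D(\partial Y)$ lies
between $g_z(Y)/2$ and $g_z(Y)$.

At least $g_z(Y)$ edges of $\partial Y$ meet $z$, so
$D(\partial Y)\le2a|\partial Y|$ for large $Y$. For the other members of
$\mathcal F(\Gamma)$, we have
$D(\partial Y)\le ad\min\{|Y|,|C\setminus Y|\}\le4a|\partial Y|$
by~\eqref{eq:small}. Theorem~\ref{thm:racke} now gives
$\sum_zg_z(Y)\le8\lambda a|\partial Y|$ for every set $Y$.

Let $X^*$ be a minimum extension of $X$ from $W\setminus Z$. By
minimality, exactly $g_z(X^*)$ edges of $\partial X^*$ meet each $z\in Z$.
Moreover, $X^*$ is a minimum extension of $X^*\cap W$ from $W$. Therefore
$|\partial_{P-Z}X|\ge\gamma|\partial X^*|-8\lambda a|\partial X^*|$.
\end{proof}

An \emph{$f$-factor} is a spanning subgraph with degree $f(v)$ at each
vertex $v$.

\begin{lemma}\label{lem:factor}
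Let $P$ be a $\gamma$-full subgraph on $W$, and let
$x:E(P)\to[\theta,1-\theta]$. Let $f:W\to\mathbb Z$ satisfy
$\sum_{v\in W\cap C}s(v)f(v)=0$ for each component $C$ of $\Gamma$. Set
$b(v)=s(v)\bigl(f(v)-\sum_{e\ni v}x_e\bigr)$ for $v\in W$, and $b(v)=0$
otherwise. If
\[
 |b(v)|\le\frac{\gamma\theta d}{4\lambda}\quad\text{for all }v,
 \qquad
 |b(Y)|\le\frac{\gamma\theta}{\lambda}|\partial Y|\quad
 \text{for all large }Y,
\]
then $P$ has an $f$-factor.
\end{lemma}
\begin{proof}
The sum of $b$ on each component is zero. By~\eqref{eq:small}, the second
bound therefore holds for every $Y\in\mathcal F(\Gamma)$.
Corollary~\ref{cor:signed} and fullness give
$|b(X)|=|b(X^*)|\le\gamma\theta|\partial X^*|\le\theta|\partial_PX|$ for
every $X\subseteq W$. By the Max-Flow Min-Cut Theorem, $P$ carries a flow
with net outflow $b(v)$ at each $v$ and absolute value at most $\theta$ on
each edge. Add to $x_e$ the flow from the positive to the negative end of
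$e$. This gives weights in $[0,1]$ with sum $f(v)$ at every $v$. Since $P$
is bipartite, there is an integral solution.
\end{proof}

\section{Proof of Theorem~\ref{thm:extract}}\label{sec:extract}
\subsection{A balanced random bipartition}
Independent signs would leave a large imbalance on a large set with a
small boundary. We therefore first group the vertices into pairs that are
rarely separated.

Process the members of $\mathcal F(\Gamma)$ from smaller to larger, and
then the components. In each set, pair as many as possible of the
positive copies that are still unpaired. Each $Y\in\mathcal F(\Gamma)$
separates at most one of these pairs, and $|\partial Y|\ge d/4$. In the
bipartite case one vertex may remain in each component, and we make these
two a final pair. We have now partitioned $V$ into \emph{pairs}. In the
bipartite case, all but at most one pair lie inside $A_1$ or $A_2$. By
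Theorem~\ref{thm:racke} and the symmetry between the two copies,
\begin{equation}\label{eq:pairs}
 \begin{minipage}{.8\textwidth}
 for every $S\subseteq V(\Gamma)$ and either sign, $S$ separates the
 copies of that sign for at most $4\lambda|\partial S|/d+1$ pairs.
 \end{minipage}
\end{equation}

Independently for each pair, give one vertex the sign $1$ and the other
the sign $-1$, uniformly at random. Call the resulting function $\sigma$,
so that $\sigma(V)=0$. An edge of $G$ is \emph{crossing} if its ends have
different signs, and \emph{inner} otherwise. Set
$W=\{v^{\sigma(v)}:v\in V\}$. We identify $V$ with $W$, and thus identify
the crossing edges of $G-Q$ with the edges of $\Gamma[W]$.

In the bipartite case, the sums of $sf$ over the intersections of $W$ with
the two components are $\frac12\sum_v(\sigma(v)\pm\tau(v))f(v)$. The
condition on $f$ in Lemma~\ref{lem:factor} thus becomes
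\begin{equation}\label{eq:zero}
 \sum_v\sigma(v)f(v)=0\quad\text{and, in the bipartite case,}\quad
 \sum_v\tau(v)f(v)=0 .
\end{equation}

The next lemma shows that passing to $W$ approximately preserves all cuts.
Vertex connectivity under sampling was studied in~\cite{CGGHK}, but we
need a bound proportional to each cut. There are too many cuts for a
direct union bound. We reduce their number by contracting random stars, a
device used for minimum-cut algorithms in~\cite{star}.

\begin{lemma}\label{lem:section}
With probability $1-o(1)$, the graph $\Gamma[W]$ is
$\Omega(\lambda^{-2})$-full.
\end{lemma}
\begin{proof}
Set $q=\lambda^2$. Select each pair independently with probability $1/q$,
and let $Z$ consist of all copies of the selected vertices. Expose
$\sigma$ on the selected pairs, and call the vertices of $Z\cap W$
\emph{centers}. A pair accounts for at most $2\mu$ edges at a given vertex
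of $\Gamma$ and at most $4d$ edges of a given cut. By Chernoff's
inequality and~\eqref{eq:basic}, with probability $1-o(1)$ the set $Z$ is
$(3/q)$-thin and every vertex of $\Gamma$ has between $d/(8q)$ and $3d/q$
edges to centers. Fix such an outcome. By Lemma~\ref{lem:delete},
$\Gamma'=\Gamma-Z$ is $\frac12$-full.

\step{Step 1. Contracting stars.}
Each vertex $v$ of $\Gamma'$ independently picks a uniformly random edge
to a center $\pi(v)$. A center has at least $d/3$ edges to $\Gamma'$, each
picked with probability at least $q/(3d)$. With probability $1-o(1)$,
every fiber of $\pi$ therefore has at least $q/20$ vertices. Suppose that
this holds, and contract the fibers in $\Gamma'$. By fullness
and~\eqref{eq:host}, every cut of a component of the contracted graph has
at least $dq/160$ edges.

The unexposed signs are independent of $\pi$. Let $S$ be a union of fibers
and set $m=|\partial_{\Gamma'}S|$. Each edge of this cut lies in
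$\Gamma[W]$ with probability at least $1/4$. Each pair affects at most
$4d$ of these edges, and each edge is affected by at most two pairs. By
McDiarmid's inequality, fewer than $m/8$ of them lie in $\Gamma[W]$ with
probability at most $2\exp(-m/(256d))$. By Lemma~\ref{lem:karger}(1),
applied to each component, the probability that this happens for some $S$
is at most
\[
 4\sum_{j\ge1}(2n)^{2j+2}\exp\Bigl(-\frac{jq}{160\cdot256}\Bigr)=o(1).
\]
Call $\pi$ \emph{good} for $\sigma$ if, for every union $S$ of fibers, at
least one eighth of $\partial_{\Gamma'}S$ lies in $\Gamma[W]$. By Markov's
inequality, with probability $1-o(1)$ the signing $\sigma$ is such that a
random $\pi$ is good with probability at least $2/3$. Also, with
probability $1-o(1)$, every vertex has at least $d/8$ edges to
$W\setminus Z$. Fix $\sigma$ with these two properties.

\step{Step 2. Approximating an arbitrary cut.}
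Let $X\subseteq W$ and $c=|\partial_{\Gamma[W]}X|$. Set $S=\pi^{-1}(X)$,
and let $U$ be the set of vertices of $W\setminus Z$ that lie in exactly
one of $S$ and $X$. Such a vertex picked an edge of
$\partial_{\Gamma[W]}X$, so $\mathbb E|U|\le8qc/d$. Hence some good $\pi$
has $|U|\le24qc/d$. For this choice,
\[
 |\partial_{\Gamma'}S|\le8(c+d|U|)=O(qc).
\]
Since $\Gamma'$ is $\frac12$-full, $S$ has an extension $S^*$ with
$|\partial S^*|=O(qc)$.

Let $U'$ be the set of centers lying in exactly one of $S^*$ and $X$. Each
has at least $d/8$ edges to $W\setminus Z$. Every such edge lies in
$\partial S^*$, lies in $\partial_{\Gamma[W]}X$, or meets $U$. Thus
$d|U'|=O(qc)$. Changing the membership of the vertices of $U\cup U'$ in
$S^*$ gives an extension of $X$ from $W$ with $O(qc)$ leaving edges.
\end{proof}

\subsection{Extracting the regular subgraph}
Set $r=\lceil3d/16\rceil$. Independently of $\sigma$ and of the other
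edges, give each edge of $G$ a type $0$, $1$, or $2$. Types $1$ and $2$
each have probability $1/8$ if the edge joins the two vertices of a pair,
and probability $1/4$ otherwise. Thus, for $i\in\{1,2\}$, every edge is
crossing and of type $i$ with probability exactly $1/8$. Let $P_i$ consist
of the crossing nonspecial edges of type $i$. We will take all of $P_1$,
about half of $P_2$, and some special edges.

\step{Step 1. The random estimates.}
With probability $1-o(1)$, the following statements hold.
\begin{enumerate}
\item[(a)] $P_1$ and $P_2$ are $\lambda^{-3}$-full on $W$, and at least
$2/5$ of the edges of every cut of $G$ have type $0$.
\item[(b)] $d_{P_i}(v)=(d-d_Q(v))/8+O(\eps d)$ for all $v$ and $i$. The
number of special crossing edges of nonzero type at $v$ is
$d_Q(v)/4+O(\eps d)$.
\item[(c)] For every large $Y$,
\[
 s(Y\cap W)=\tfrac12s(Y)+O(\eps|\partial Y|/d),\qquad
 \langle P_i,Y\rangle=\tfrac d{16}s(Y)+O(\eps|\partial Y|).
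\]
\item[(d)] $|F\cap E(P_1)|\ge|F|/16-L_1d$ for every $F\in\mathcal E$.
\end{enumerate}
Statement~(a) follows from Lemmas~\ref{lem:section}
and~\ref{lem:karger}(2). For~(b), condition on the pair containing $v$ and
use McDiarmid's inequality, with $\sum c_i^2=O(\mu d)$.

For the first part of~(c), observe that
$s(Y\cap W)-\frac12s(Y)=\frac12\sum_{v^\pm\in Y}\sigma(v)$.
By~\eqref{eq:pairs}, only $O(\lambda|\partial Y|/d)$ pairs contribute to
this sum, and $\eps^2T/\lambda\ge\lambda^9$. For the second part, each
edge of $\Gamma$ lies in $P_i$ with probability $1/16$, and
\begin{equation}\label{eq:signed}
 \langle\Gamma,Y\rangle=d\,s(Y)+O(|Q|).
\end{equation}
Now use~\eqref{eq:basic} and McDiarmid's inequality with
$\sum c_i^2=O(d|\partial Y|)$. For~(d), the mean is at least
$(|F|-3dL_1)/8$ and $\sum c_i^2=O(d|F|)$, so the deviation is at most
$|F|/16+\lambda d$.

\step{Step 2. Choosing the special edges.}
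We choose a set $Q'$ of special crossing edges of nonzero type with
\begin{equation}\label{eq:special}
 \omega(Q')=r\iota,\qquad
 d_{Q'}(v)=\tfrac3{16}d_Q(v)+O(\eps d)\quad(v\in V).
\end{equation}
In the ordinary case, take $Q'=\emptyset$ and ignore the first equation.
Otherwise, let $m_i$ be the number of edges inside $A_i$, so that
$m_1-m_2=d\iota$ by~\eqref{eq:omega}. Call a special edge \emph{available}
if it is crossing and has nonzero type. The availability of two edges is
independent unless they join the same two pairs. If $m_i\ge\eps d$, the
number of available edges inside $A_i$ therefore has variance at most
$4\mu m_i$. By Chebyshev's inequality, it is $(1+O(\eps))m_i/4$ with
probability $1-o(1)$. Fix an outcome with this property and (a)--(d).

Set $m_2'=\lfloor3m_2/16\rfloor$ if $m_2\ge\eps d$, and $m_2'=0$
otherwise. Set $m_1'=m_2'+r\iota$. If $m_i<\eps d$, then $m_i'=0$. If
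$m_i\ge\eps d$, then $m_i'=(3/16+O(\eps))m_i$; here we use that
$m_1\ne m_2$ implies $m_1\ge d$. Choose $m_i'$ available edges inside each
$A_i$ uniformly at random. By~(b) and the hypergeometric bound, some
choice satisfies~\eqref{eq:special}.

\step{Step 3. Correcting the degrees.}
Apply Lemma~\ref{lem:factor} to $P_2$ with $\gamma=\lambda^{-3}$,
$x_e=\theta=1/2$, and $f(v)=r-d_{P_1}(v)-d_{Q'}(v)$. The
equations~\eqref{eq:zero} hold because $\sigma(V)=0$, all chosen edges are
crossing, and $\omega(Q')=r\iota$. By~(b) and~\eqref{eq:special}, we have
$b(v)=O(\eps d)$. For large $Y$, statement~(c) gives
\begin{align*}
 b(Y)&=r\,s(Y\cap W)-\langle P_1,Y\rangle-\tfrac12\langle P_2,Y\rangle
       +O(|Q|)\\
 &=\bigl(\tfrac r2-\tfrac{3d}{32}\bigr)s(Y)+O(\eps|\partial Y|)
 =O(\eps|\partial Y|),
\end{align*}
since $|s(Y)|=O(|\partial Y|/d)$ by~\eqref{eq:signed}. As
$\eps=o(\lambda^{-4})$, the lemma gives an $f$-factor of $P_2$. Its union
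with $P_1$ and $Q'$ is an $r$-regular spanning subgraph $B$ of crossing
edges. The required bound on $|F\cap E(B)|$ follows from~(d).

It remains to check the robustness of $G-B$. Its degree $d'=d-r$ is at
least $4d/5$, so $\mu\le d'/(8L')$ for $L'=L/10$. Since $B$ has no edge of
type $0$, a cut of $G-B$ with fewer than $d'L'$ edges comes from a cut of
$G$ with fewer than $dL$ edges. It has a side $X$ with $|X|<4L$. Each
vertex of $X$ sends at least $d'-4L\mu\ge0.3d$ edges of $G-B$ across the
cut, so $|X|<4L'$. This proves Theorem~\ref{thm:extract}.\qed

\section{Proof of Theorem~\ref{thm:absorb}}\label{sec:absorb}
Construct $\sigma$, $W$, $Q'$, and $B$ as in Section~\ref{sec:extract},
using the empty family of edge sets. Set $H=B-Q'$. Since $H$ contains
$P_1$, it is $\lambda^{-3}$-full on $W$. Since $d_Q(v)\le d/2$,
equation~\eqref{eq:special} gives
\begin{equation}\label{eq:H}
 d_{Q'}(v)\le0.51r,\qquad d_H(v)\ge0.49r .
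\end{equation}
For $Y\in\mathcal F(\Gamma)$, let $E_Y$ be the set of edges of $G-Q$ with
a lift in $\partial Y$. Let $\mathcal E$ consist of $Q$, the sets $E_Y$,
and the cuts $\partial_GX$ with $X\in\mathcal F(G)$.

Let $R$ be as in the theorem, and set $t=\lceil d/\lambda^{12}\rceil$. We
find $t$ edge-disjoint perfect matchings of $B\cup R$ that cover all inner
edges of $R$. What remains of $B\cup R$ is then regular and bipartite, so
K\"onig's Theorem completes the proof.

An inner edge is \emph{positive} or \emph{negative} according to the sign
of its ends. The graph $R$ has equally many of each kind, because it is
regular and $\sigma(V)=0$. We first distribute the inner edges among
edge-disjoint matchings $N_1,\ldots,N_t$ of $(B\cup R)-H$ such that
\begin{equation}\label{eq:classes}
 \sigma(V(N_j))=0\quad\text{and, in the bipartite case,}\quad
 \omega(N_j)=\iota .
\end{equation}
We then complete each $N_j$ using edges of $H$.

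\step{Step 1. The special edges.}
In the ordinary case, start with every $N_j$ empty and set $U=\emptyset$.
In the bipartite case, let $U=\{v:d_Q(v)>t/100\}$, so that
$|U|\le600\lambda^{12}L_1$. Call an inner edge of $R$ \emph{awkward} if it
is special or meets $U$. The number of awkward edges is at most
\[
 11\eta L_1d+k|U|=O(\lambda^{-13}d),
\]
which is less than $t$.

Suppose first that $\iota=0$. By~\eqref{eq:omega}, we can match the edges
of $B\cup R$ inside $A_1$ with those inside $A_2$. Whenever one of two
matched edges is awkward, put both in a matching $N_j$ of their own. Put
each remaining awkward edge in a matching of its own.

Suppose next that $\iota\ge1$. Put the awkward edges in distinct
matchings. For $j=1,\ldots,t$, add to $N_j$ unused edges of $Q'$ inside
$A_1$ so that $\omega(N_j)=\iota$. To see that this is possible, note that
at least $r\iota-t(\iota+1)\ge0.9r\iota$ such edges are unused.
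By~\eqref{eq:H} and Vizing's Theorem for multigraphs, they can be colored
with at most $0.51r+\mu\le0.6r$ colors. So they contain a matching of size
$\iota+1$. If $N_j$ contains an awkward edge with $i\in\{0,1,2\}$ ends in
$A_1$, we need $\iota+1-i$ new edges, and at most $i$ edges of this
matching are blocked. If $N_j$ is empty, we need $\iota$ edges.

Each $N_j$ now has at most two inner edges. Add at most two inner edges of
$R$ that are not awkward to obtain $\sigma(V(N_j))=0$. There are enough
of these. Indeed, $\{v:\sigma(v)=\tau(v)\}$ has $n/2+O(1)$ vertices, so at
least $k\eta^{-12}\ge\eta^{-8}d$ edges of $R$ leave it. Every nonspecial
one is inner. Hence $R$ has at least $\eta^{-8}d/3$ inner edges of each
sign, whereas only $O(t+L_1k)$ are awkward, already used, or incident with
$V(N_j)$.

The matchings now satisfy~\eqref{eq:classes}. Each has $O(L_1)$ edges, and
together they contain at most $4t$ inner edges. Let $I$ be the set of
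unused inner edges of $R$. It has equally many positive and negative
edges, none of which is special or meets $U$.

\step{Step 2. Coupling positive and negative edges.}
Choose one end of each edge of $I$ as its \emph{root}, and let $g(v)$ be
$\sigma(v)$ times the number of edges rooted at $v$. Then $g(V)=0$. We
claim that
\begin{equation}\label{eq:g}
 |g(X)|=O(\lambda\eta|\partial_GX|)\qquad(X\in\mathcal F(G)).
\end{equation}
If $|\partial_GX|<dL$, this follows from $|g(v)|\le\eta d$
and~\eqref{eq:robust}. Otherwise, $|\partial_RX|\le2\eta|\partial_GX|$ by
the choice of $\mathcal E$. Crossing edges inside $X$ cancel in the sum
$\sum_{v\in X}\sigma(v)d_R(v)=k\sigma(X)$. Therefore
\[
 |g(X)|\le k|\sigma(X)|+2|\partial_RX|+4t .
\]
Applying~\eqref{eq:pairs} to the set of all copies of vertices of $X$
gives $|\sigma(X)|\le8\lambda|\partial_GX|/d+1$. This
proves~\eqref{eq:g}.

By Corollary~\ref{cor:signed}, we can partition $I$ into \emph{couples},
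each consisting of a positive and a negative edge, so that every
$X\subseteq V$ separates the two roots of only
$O(\lambda^2\eta|\partial_GX|)$ couples. For a couple $c$, let
$V(c)\subseteq W$ be its set of four ends. We claim that, for large $Y$,
\begin{equation}\label{eq:couples}
 \sum_c|s(Y\cap V(c))|=O(\lambda^2\eta|\partial Y|).
\end{equation}
Let $\phi(u)\in\{0,1,2\}$ be the number of copies of $u$ in $Y$. Suppose
that $uv\in I\setminus E_Y$ is positive and has root $u$. The edge
$u^-v^+$ is not in $\partial Y$, so the ends $u^+,v^+$ contribute
$\phi(u)$ to $s(Y\cap V(c))$. Likewise, a negative edge outside $E_Y$ with
root $u'$ contributes $-\phi(u')$. The left side of~\eqref{eq:couples} is
thus at most $\sum_c|\phi(u)-\phi(u')|+|I\cap E_Y|$. The last term is at
most $9\eta|\partial Y|$ by the choice of $\mathcal E$. Applying the bound
on separated roots to the sets $\{\phi\ge1\}$ and $\{\phi\ge2\}$ gives
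\[
 \sum_c|\phi(u)-\phi(u')|
 \le O(\lambda^2\eta)\sum_{vw\in E(G)}|\phi(v)-\phi(w)|
 \le O(\lambda^2\eta)(|\partial Y|+2|Q|).
\]
This proves~\eqref{eq:couples}.

\step{Step 3. Distributing the couples.}
Take the couples in any order. Add each to a matching $N_j$ chosen
uniformly among those that cover none of its four vertices. This
preserves~\eqref{eq:classes}. A vertex outside $U$ is covered by at most
$k+t/100$ of the matchings, so there are always at least $t/2$ choices.
Whatever the earlier choices, a couple therefore enters a given $N_j$ with
probability at most $2/t$.

Suppose that the couples have weights in $[0,w]$ with total $\Sigma$. By
comparison with independent choices and Chernoff's inequality, the weight
entering $N_j$ is at most $4\Sigma/t+O(w\log n)$ with probability at least
$1-n^{-4}$. We use the following weights, where $Y$ is large and
$v\in V(\Gamma)$.
\[
\begin{array}{l@{\qquad}c@{\qquad}c}
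\text{Weight of }c & w & \text{Bound on }\Sigma\\[2pt]
|s(Y\cap V(c))| & 2 & O(\lambda^2\eta|\partial Y|)\\
\text{number of edges of $\partial Y$ meeting }V(c) & 4d & 2k|\partial Y|\\
\text{number of edges of $\Gamma$ from $v$ to }V(c) & 4\mu & kd
\end{array}
\]
Let $Z_j=V(N_j)$, viewed as a subset of $W$. We have
$\lambda^2\eta d/t\le\lambda^{-31}$ and $k/t\le\lambda^{-33}$. The
$O(L_1)$ vertices from Step~1 occur only in the bipartite case, where
$L_1=o(\eps T)$. Using~\eqref{eq:basic}, we obtain an outcome in which,
for every $j$,
\begin{equation}\label{eq:Z}
 Z_j\text{ is $\eps$-thin},\qquad
 |s(Y\cap Z_j)|\le\eps|\partial Y|/d\quad\text{for every large }Y .
\end{equation}
By Lemma~\ref{lem:delete}, $H-Z_j$ is $(\lambda^{-3}/2)$-full.

\step{Step 4. Completing the matchings.}
Give each edge of $H$ an independent uniformly random index in
$\{1,\ldots,t\}$. Let $H_j$ be the spanning subgraph of $H-Z_j$ formed by
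the edges of index $j$. It suffices to find a perfect matching in every
$H_j$. By Lemma~\ref{lem:karger}(2), with probability $1-o(1)$ every $H_j$
is $\gamma$-full for $\gamma=1/(4\lambda^3t)$.

For $e=uv\in E(H)$, set $y_e=r/(d_H(u)d_H(v))$, and let
$y(v)=\sum_{e\ni v}y_e$. By~\eqref{eq:H}, we have $1/r\le y_e\le5/r$.
Since $d_H(u)+d_{Q'}(u)=r$,
\[
 y(v)-1=\frac1{d_H(v)}\sum_{e=uv\in E(H)}\frac{d_{Q'}(u)}{d_H(u)}.
\]
It follows that
\begin{equation}\label{eq:y}
 |y(v)-1|=O(\mu|Q|/d^2)=O(\eps),\qquad
 \sum_{v\in W}|y(v)-1|=O(|Q|/d)=O(\eps T).
\end{equation}

We apply Lemma~\ref{lem:factor} to $H_j$ with $f=1$, $x_e=ty_e$, and
$\theta=t/r$. The equations~\eqref{eq:zero}, with sums over
$V\setminus V(N_j)$, follow from~\eqref{eq:classes}. Consider the function
$b$ in that lemma. By~\eqref{eq:Z} and~\eqref{eq:y}, its expectation over
the random indices satisfies $\mathbb E\,b(v)=O(\eps)$. For large $Y$,
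\[
 \mathbb E\,b(Y)=s(Y\cap W)-s(Y\cap Z_j)-\langle H-Z_j,Y\rangle,
\]
where the edges have weights $y_e$. By~\eqref{eq:y}, we have
$s(Y\cap W)-\langle H,Y\rangle=O(\eps T)$. Passing from $H$ to $H-Z_j$
changes the bracket by at most $5\eps|\partial Y|/r$, by thinness.
Together with~\eqref{eq:Z}, this gives
$\mathbb E\,b(Y)=O(\eps|\partial Y|/d)$.

The random parts of $b(v)$ and $b(Y)$ are signed sums of independent terms
of size $O(\lambda^{-12})$. Their absolute values have total expectation
$O(1)$ and $O(|\partial Y|/d)$, respectively. Since
$\eps^2\lambda^{12}=\lambda^2$, Chernoff's inequality shows that, with
probability $1-o(1)$,
\[
 b(v)=O(\eps),\qquad b(Y)=O(\eps|\partial Y|/d)
\]
for all $j$, all $v$, and all large $Y$. Finally,
$\gamma\theta/\lambda=1/(4\lambda^4r)$ and $\eps=o(\lambda^{-4})$. Thus
Lemma~\ref{lem:factor} gives a perfect matching of each $H_j$. Its union
with $N_j$ is a perfect matching of $B\cup R$. These $t$ matchings are
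edge-disjoint and cover every inner edge of $R$, as required.\qed

\section{Sharpness construction}\label{sec:sharp}
The following standard construction combines the Petersen multigraphs of
Seymour~\cite{Seymour} with vertex replacement in the style of
Meredith~\cite{Meredith}; compare the examples in~\cite{CFS}. It shows
that the cut condition in Theorems~\ref{thm:overfull}
and~\ref{thm:regular} is best possible up to the factor $\ell(n)$.

\begin{proposition}\label{prop:sharp}
Let $m$ be a positive odd integer and let $\Delta=3m$. There is a
$\Delta$-regular class~2 graph on $10\Delta$ vertices that has no overfull
set and no cut with fewer than $\Delta-1$ edges.
\end{proposition}
\begin{proof}
Let $P$ be the Petersen graph with each edge replaced by $m$ parallel
edges. Replace each vertex of $P$ by a copy of $K_\Delta$, attaching one
of its incident edges to each vertex of the clique. The resulting graph
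$G$ is simple and $\Delta$-regular.

A cut that splits a clique has at least $\Delta-1$ edges. Any other cut is
a cut of $P$ and has at least $3m$ edges. If $|X|$ is odd, then
$|\partial_GX|\equiv\Delta\pmod2$, so $|\partial_GX|\ge\Delta$ and $X$ is
not overfull.

Suppose that $G$ has a $1$-factorization. Each clique has odd order and
exactly $\Delta$ leaving edges, so each factor contains exactly one of
them. We thus obtain a $1$-factorization of $P$. A perfect matching of the
Petersen graph contains zero or four of the ten edges of its outer and
inner $5$-cycles. Hence $4$ divides $10m$, which is impossible for odd
$m$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{star} S. Apers, Y. Efron, P. Gawrychowski, T. Lee,
S. Mukhopadhyay, and D. Nanongkai, Cut query algorithms with star
contraction, \emph{Proc. 63rd IEEE FOCS} (2022).
\bibitem{CGGHK} K. Censor-Hillel, M. Ghaffari, G. Giakkoupis, B. Haeupler,
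and F. Kuhn, Tight bounds on vertex connectivity under sampling,
\emph{ACM Trans. Algorithms} 13 (2017).
\bibitem{CFS} G. Chen, F. Folz, and S. Shan, A sharp form of the Overfull
Conjecture, arXiv:2611.32763 (2026).
\bibitem{CMS} G. Chen, J. McDonald, and S. Shan, Towards the Overfull
Conjecture II, arXiv:2607.02270 (2026).
\bibitem{CH} A. G. Chetwynd and A. J. W. Hilton, Star multigraphs with
three vertices of maximum degree, \emph{Math. Proc. Cambridge Philos.
Soc.} 100 (1986), 303--317.
\bibitem{CSC} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour les
groupes et les vari\'et\'es, \emph{Rev. Mat. Iberoamericana} 9 (1993),
293--314.
\bibitem{CKLOT} B. Csaba, D. K\"uhn, A. Lo, D. Osthus, and A. Treglown,
Proof of the $1$-factorization and Hamilton decomposition conjectures,
\emph{Mem. Amer. Math. Soc.} 244 (2016).
\bibitem{FJ} A. Ferber and V. Jain, $1$-factorizations of pseudorandom
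graphs, arXiv:1803.10361; \emph{Random Structures Algorithms} 57 (2020).
\bibitem{Hakimi} S. L. Hakimi, On realizability of a set of integers as
degrees of the vertices of a linear graph I, \emph{J. Soc. Indust. Appl.
Math.} 10 (1962), 496--506.
\bibitem{Holyer} I. Holyer, The NP-completeness of edge-coloring,
\emph{SIAM J. Comput.} 10 (1981), 718--720.
\bibitem{JS} F. Jaeger and T. Swart, Problem session, \emph{Ann. Discrete
Math.} 9 (1980), 304--305.
\bibitem{JLR} S. Janson, T. \L uczak, and A. Ruci\'nski, \emph{Random
Graphs}, Wiley, 2000.
\bibitem{Karger} D. R. Karger, Random sampling in cut, flow, and network
design problems, \emph{Math. Oper. Res.} 24 (1999), 383--413.
\bibitem{KS} D. R. Karger and C. Stein, A new approach to the minimum cut
problem, \emph{J. ACM} 43 (1996), 601--640.
\bibitem{KO} D. K\"uhn and D. Osthus, Hamilton decompositions of regular
expanders: applications, \emph{J. Combin. Theory Ser. B} 104 (2014), 1--27.
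\bibitem{McD} C. McDiarmid, On the method of bounded differences,
\emph{Surveys in Combinatorics 1989}, Cambridge University Press, 148--188.
\bibitem{Meredith} G. H. J. Meredith, Regular $n$-valent $n$-connected
nonHamiltonian non-$n$-edge-colorable graphs, \emph{J. Combin. Theory
Ser. B} 14 (1973), 55--60.
\bibitem{PR} L. Perkovi\'c and B. Reed, Edge coloring regular graphs of
high degree, \emph{Discrete Math.} 165/166 (1997), 567--578.
\bibitem{Racke} H. R\"acke, Minimizing congestion in general networks,
\emph{Proc. 43rd IEEE FOCS} (2002), 43--52.
\bibitem{Seymour} P. D. Seymour, On multi-colourings of cubic graphs, and
conjectures of Fulkerson and Tutte, \emph{Proc. London Math. Soc.} 38
(1979), 423--460.
\bibitem{Vizing} V. G. Vizing, On an estimate of the chromatic class of a
$p$-graph, \emph{Diskret. Analiz} 3 (1964), 25--30.
\end{thebibliography}
\end{document}
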